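# Harnack inequalities for Sierpiński carpets without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barlow and Bass proved a uniform Harnack inequality and sub-Gaussian heat kernel bounds for Sierpiński carpets with a central cubic hole. We prove the same conclusions, in every dimension, for self-similar carpets that need have no symmetry. The hole may have any fixed Lipschitz lattice shape and any interior position, provided the subdivision number is large. We also give a criterion for holes of macroscopic size. For planar rectangular holes and large subdivision numbers, it is sharp off an explicit critical curve.

## 1. Introduction

### The carpets

Let $d\ge2$ and $Q_q=q+[0,1]^d$ for $q\in\mathbb Z^d$. A *shape* is a nonempty finite union $H$ of cubes $Q_q$ such that $\Omega=\mathbb R^d\setminus H$ is a connected Lipschitz domain. The set $H$ need not be connected. Write $|H|$ for its volume and $l_H$ for the longest side of its bounding box.

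Fix $\delta\in(0,1]$. A triple $(k,a,b)\in\mathbb N\times\mathbb N\times\mathbb Z^d$ is *admissible* if
$$b+aH\subset[\delta a,\,k-\delta a]^d .$$
This implies $a(l_H+2\delta)\le k$. For $a=1$, admissibility says only that the hole $b+H$ lies in the interior of $[0,k]^d$. Put
$$X_0=\mathbb R^d,\qquad X_{n+1}=X_n\setminus k^n\big(b+a\operatorname{int}H+k\mathbb Z^d\big),\qquad \widehat F_n=X_n\cap[0,k^n]^d .$$
The pre-carpet is $\widehat F=\bigcup_n\widehat F_n$, and the unbounded carpet is $\widetilde F=\bigcap_nk^{-n}\widehat F$. Let $N=k^d-a^d|H|$ and $d_f=\log N/\log k$. The carpets of [BB93] are those for which $H=[0,1]^d$ and the hole is central.

Call the carpet *regular* if the following hold for some $d_w$ with $d_s:=2d_f/d_w\in(1,d_f)$.

**(R1)** Let $D_n=(-1,k^n)^d$. There is $c$, independent of $n$, such that every positive harmonic function $h$ on $D_n\cap\widehat F$, with Neumann conditions on $\partial\widehat F$, satisfies $h(x)\le c\,h(y)$ for $x,y\in D_{n-1}\cap\widehat F$.

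**(R2)** The transition density of reflecting Brownian motion on $\widehat F$ is bounded above and below by expressions of the form
$$c\,t^{-d_s/2}\exp\Big(-c'\big(|x-y|^{d_w}/t\big)^{1/(d_w-1)}\Big)\tag{1}$$
when $t\ge\max(1,|x-y|)$, and of the form $c\,t^{-d/2}\exp(-c'|x-y|^2/t)$ otherwise.

**(R3)** There is a Feller diffusion on $\widetilde F$, symmetric for Hausdorff measure, whose density has two-sided bounds of the form (1) for all $t>0$.

### Previous results

Barlow and Bass [BB93, BB99] proved regularity for central cubic holes and, more generally, for *generalized Sierpiński carpets*. By definition these are invariant under all isometries of the cube. Uniqueness of the diffusion was proved in [BBKT]. Murugan [Mu] recently proved $p$-Poincaré inequalities on the same class for every $p>1$. Combined with Eriksson-Bique's solution of the resistance conjecture [EB], this gives an analytic proof of the Barlow–Bass theorem.

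The analytic method of Kusuoka and Zhou [KZ] has been extended by Kigami [Ki], and by Cao and Qiu [CQ1, CQ2], whose cells need not lie on a grid. These works also use symmetries of the carpet to verify the key estimate. Anisotropic diffusions on the standard planar carpet are treated in [BHHW, CCQ]. I know of no earlier proof of (R1) or (R2) for a self-similar carpet of the above kind with trivial symmetry group.

### New results

**Theorem A.** *Fix $d\ge2$, a shape $H$, and $\delta\in(0,1]$.*

1. *There is $\varepsilon>0$ such that every admissible triple with $a/k\le\varepsilon$ gives a regular carpet. In particular, for all $k\ge k_0(H)$, removing a translate of $H$ from any interior position of the $k^d$ grid gives a regular carpet.*
2. *If $H$ is a cube, all but finitely many admissible triples give regular carpets. The same holds whenever the linear parts of the lattice isometries preserving $H$ act irreducibly on $\mathbb R^d$.*

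Part 1 assumes no symmetry of the hole or of its position. Part 2 removes the word "central" from the theorems of [BB93], with finitely many exceptions for each $d$ and $\delta$.

Both parts follow from one criterion. For $0<\alpha<1/l_H$ and a positive definite matrix $A$, define the symmetric matrix $\Phi_\alpha(A)$ by
$$\Phi_\alpha(A)\xi\cdot\xi=\min\Big\{\int_{\mathbb T^d\setminus\alpha H}A\nabla\psi\cdot\nabla\psi:\ \psi-\xi\cdot x\in H^1(\mathbb T^d\setminus\alpha H)\Big\},$$
where $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Put $\Phi_0(A)=A$. Call $\alpha$ *balanced* if $\Phi_\alpha(A_*)=\lambda A_*$ for some positive definite $A_*$ and some $\lambda>0$. In particular, $0$ is always balanced.

**Theorem B.** *Consider a sequence of admissible triples with $k\to\infty$ and $a/k\to\alpha$, where $\alpha$ is balanced. All but finitely many of the carpets are regular, and $d_s\to d$. If $\alpha>0$, then*
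$$d_w=2+\frac{\log\big((1-\alpha^d|H|)/\lambda\big)+o(1)}{\log k}.$$

For $d\ge3$ this includes the transient case $d_s>2$. Some hypothesis on large holes is necessary, as the next result shows.

**Theorem C.** *Let $d=2$ and $H=[0,h_1]\times[0,h_2]$. Put $\Theta(s,t)=\max\{t(2-s),\,s(2-t)\}$.*

1. *If $0<\alpha<1/l_H$ and $\Theta(\alpha h_1,\alpha h_2)<1$, then $\alpha$ is balanced.*
2. *(R1) fails for every admissible triple with $\Theta(ah_1/k,ah_2/k)>1$.*

The thresholds in Theorems A and B are not explicit. We make no claim about the remaining small values of $k$, the curve $\Theta=1$, or the uniqueness or self-similarity of the diffusion in (R3).

### Method

We replace reflection coupling by an induction on the periodic sets $X_n$. Three energy estimates pass from one level to the next *with the same constants*, as long as the effective conductivity matrix has bounded eccentricity (§3). We then show that the holes keep the eccentricity bounded (§§4–5).

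The three estimates are related to the constants of [KZ] and to the cutoff Sobolev inequality [AB]. Correctors and dual test fields are standard tools of homogenization [JKO]. Homogenization over infinitely many scales appears in [Ko, BO]. The idea that holes restore isotropy, and the comparison of shorting with cutting, come from [BHHW]. Eigenvalue problems for renormalization maps are familiar for finitely ramified fractals [Sa].

## 2. Frames

Until §6, $C$ denotes constants depending only on $d,H,\delta$. Lattice distances are in the supremum norm. For functions on $\mathbb Z^d$, put $D_ig(q)=g(q+e_i)-g(q)$. A sum $\sum|Dg|^2$ runs over the edges on which $g$ is defined.

### Geometry

Two holes, of any generations, are either nested or at distance at least 1. Hence $X_n$ and $\widehat F$ are closures of Lipschitz domains. In particular:

**(G)** The unit cubes of $X_n$, or of $\widehat F$, that contain a given point are connected through common faces.

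If an open box $B$ contains $H$, then $B\setminus H$ is connected: project paths in $\Omega$ onto a slightly smaller closed box. Thus the set $Z$ of the $N$ retained unit cubes of $[0,k]^d$ is connected through faces. Admissibility gives $N\ge k^d/C$.

**Lemma 1.** *Let $B$ be a lattice box containing $b+aH$ with margin at least $\delta a$. Every function $g$ on the unit cubes of $B$ outside the hole has an extension $\bar g$ to all unit cubes of $B$ with $\sum|D\bar g|^2\le C\sum|Dg|^2$.*

*Proof.* Give each vertex of a retained cube the average of $g$ over the retained cubes of $B$ containing it. Interpolate multilinearly to obtain a function $f$. By (G),
$$\int|\nabla f|^2+\sum_q\int_{Q_q}(f-g(q))^2\le C\sum|Dg|^2.$$
Let $B_0$ be the bounding box of $H$ enlarged by $\delta$. Since $\operatorname{int}B_0\setminus H$ is a connected Lipschitz domain, its $H^1$ functions extend across $H$ with the Dirichlet integral increased by at most a factor $C$. Rescale this extension by $a$ and apply it to $f$. Define $\bar g$ in the hole by taking cube averages. The Poincaré inequality on pairs of adjacent cubes gives the claim. ∎

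### Effective matrices

Define the symmetric matrix $B_n$ by
$$B_n\xi\cdot\xi=\min\int_{k^{-n}X_n\cap Q_0}|\nabla u|^2,$$
where $u$ is locally $H^1$ on $k^{-n}X_n$ and $u(x+z)=u(x)+\xi\cdot z$ for $z\in\mathbb Z^d$. It is positive definite because $k^{-n}X_n$ contains a neighbourhood of $\partial Q_0$. Put
$$c_n=\lambda_{\max}(B_n),\qquad A_n=B_n/c_n,\qquad A_n^+=B_{n+1}/c_n .$$
Then $A_0=I$ and $A_n^+\le A_n$. Write $\operatorname{ecc}(A)=\lambda_{\max}(A)/\lambda_{\min}(A)$.

When working *at level $n$*, we write $X=k^{-n}X_n$, $dm=c_n^{-1}dx$ on $X$, and $A=A_n$. The *cell* $q$ is $X\cap Q_q$, and
$$E_q(f,g)=\int_{X\cap Q_q}\nabla f\cdot\nabla g\,dm,\qquad E_q(f)=E_q(f,f).$$
A function on a union of cells is always assumed to be $H^1$ on bounded parts of the interior of that union. A *block* is a cube $kz+[0,k]^d$ with $z\in\mathbb Z^d$. A cell is *retained* if it is not in a hole $b+aH+kz$. By scaling,
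$$k^dA_n^+\xi\cdot\xi=\min\Big\{\sum_{q\in Z}E_q(f):\ f(x+kz)=f(x)+k\xi\cdot z\Big\},\tag{2}$$
where $f$ is defined on the retained cells.

Let $u_\xi=\sum\xi_iu_i$ be the minimizer defining $B_n\xi\cdot\xi$. By periodization, it is orthogonal in energy to every compactly supported function on $X$. Put $\Pi_qf=(E_q(u_i,f))_{i=1}^d$. Since $E_q(u_\eta)=A\eta\cdot\eta$,
$$|\eta\cdot\Pi_qf|\le(A\eta\cdot\eta)^{1/2}E_q(f)^{1/2}.\tag{3}$$

**Definition.** A *$(U,L,S)$-frame* at level $n$ consists of two objects:

- a function $\varphi\in H^1(X)$ vanishing outside $[-1,1]^d$, with $|\varphi|\le2$, whose translates $\varphi_z=\varphi(\cdot-z)$, $z\in\mathbb Z^d$, sum to 1;
- a probability measure $\ell$ with bounded density on the cell $0$.

Put
$$\ell f(q)=\int f(q+\cdot)\,d\ell,\qquad\omega=\sum_z|\nabla\varphi_z|^2,\qquad d\nu=\omega\,dm+\frac{dx}{|X\cap Q_0|}\quad\text{on }X.$$
We require, for all $f$ and $i$,
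$$\nu(Q_0)\le U,\tag{U}$$
$$|D_i\ell f(0)|^2\le L\,(E_0(f)+E_{e_i}(f)),\tag{L}$$
$$\int_{Q_0}(f-\ell f(0))^2\,d\nu\le S\,E_0(f).\tag{S}$$

For the rest of this section, assume that there is such a frame and that $\operatorname{ecc}(A)\le\Lambda$. The letter $K$ denotes constants depending only on $d,H,\delta,\Lambda,U,L,S$. They do not depend on $n,k,a,b$.

For $g:\mathbb Z^d\to\mathbb R$, put $[g]=\sum_zg(z)\varphi_z$. On a cell, for any constant $t$,
$$|[g]-t|\le C\max|g-t|,\qquad|\nabla[g]|\le C\omega^{1/2}\max|g-t|,\tag{4}$$
where the maxima are over the vertices of the cell. By (S), multiplication by $[g]$ preserves $H^1$ locally.

Let $v_i=\sum_zz_i\varphi_z$. Then $|\nabla v_i|^2\le C\omega$, and $w_i=u_i-v_i$ is periodic. Normalize $u_i$ so that $\ell w_i=0$. By (U) and (S),
$$E_0(w_i)+\int_{Q_0}w_i^2\,d\nu\le K.\tag{5}$$

**Lemma 2.** *For smooth $\psi$, the function $\mathcal I\psi=[\psi]+\sum_i[\partial_i\psi]w_i$ satisfies*
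$$E_q(\mathcal I\psi-u_{\nabla\psi(q)})\le K\sup_{Q_q}|\nabla^2\psi|^2.$$

*Proof.* Let $\psi_1$ be $\psi$ minus its first-order Taylor polynomial at $q$. Up to a constant, the difference equals $[\psi_1]+\sum_i[\partial_i\psi_1]w_i$. Apply (4) and (5). ∎

Write $\operatorname{osc}_q\eta$ for the oscillation of $\eta$ over the lattice points within distance 2 of $q$.

**Lemma 3.** *Let $\eta:\mathbb Z^d\to\mathbb R^d$ have finite support, and let $f$ be defined on all cells within distance 2 of that support. Then*
$$\Big|\sum_q\eta(q)\cdot\big(\Pi_qf-A\,D\ell f(q)\big)\Big|\le K\sum_q(\operatorname{osc}_q\eta)\,E_q(f)^{1/2}.$$
*The same holds with sums over one period if $\eta$ is $k\mathbb Z^d$-periodic and $f(x+kz)=f(x)+k\xi\cdot z$.*

*Proof.* It suffices to treat the field $\eta e_i$ with $\eta$ scalar. Let $g=\ell f$. We have $\sum_qE_q(u_i,[\eta]f)=0$. Expand by the product rule. On the cell $q$, replace the undifferentiated factors $[\eta]$ and $f$ by $\eta(q)$ and $g(q)$. By (4) and (S), up to an error of the permitted size,
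$$\sum_q\eta(q)E_q(u_i,f)=-\sum_z\eta(z)\sum_{y\in\{0,1\}^d}\pi_y\,g(z-y),\qquad\pi_y=E_0(u_i,\varphi_y).$$
Here $|\pi_y|\le K$, $\sum_y\pi_y=0$, and $\sum_y\pi_yy_j=E_0(u_i,v_j)=A_{ij}$.

Put $y^{j}=(y_1,\dots,y_j,0,\dots,0)$. Then $g(z)-g(z-y)=\sum_jy_jD_jg(z-y^j)$, so the right side equals
$$\sum_q\sum_{y,j}\pi_yy_j\,\eta(q+y^j)\,D_jg(q).$$
By (L), replacing $\eta(q+y^j)$ by $\eta(q)$ causes another permitted error. This proves the first assertion. For the second, restrict $\eta$ to $[0,jk)^d$, divide by $j^d$, and let $j\to\infty$. ∎

Let $J$ be a smooth divergence-free field with bounded gradient, and let $r\ge1$. Let $\widehat J_i(q)$ be the flux of $J(\cdot/r)$ from $Q_q$ to $Q_{q+e_i}$. The divergence theorem gives
$$\widehat J(q)=J(q/r)+O(1/r),\qquad\sum_q\widehat J(q)\cdot Dg(q)=0\tag{6}$$
for finitely supported $g$. The identity also holds over a period when $\widehat J$ and $g$ are periodic.

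## 3. Frames pass to the next level

**Proposition 4.** *For each $\Lambda\ge1$ there are $U,L,S,k_1$, depending only on $d,H,\delta,\Lambda$, with the following properties. Level $0$ has a $(U,L,S)$-frame. If $k\ge k_1$, level $n$ has such a frame, and $\operatorname{ecc}(A_n)\le\Lambda$, then level $n+1$ has such a frame and $1\le c_n/c_{n+1}\le2L$.*

*Proof.* At level 0 use the multilinear hat function and Lebesgue measure. We will choose $L=C\Lambda$, then $U=CL$ and $S=CL^2$, all large enough for level 0. We choose $k_1$ last.

Work in the coordinates of level $n$. The cells of level $n+1$ are then the retained parts of blocks. Their energies carry the factor $\tau k^{2-d}$, where $\tau=c_n/c_{n+1}\ge1$.

**Step 1: the new averages.** For each $i$, admissibility gives an interval in $[0,k]$ of length at least $k/C$ that misses the $i$th projection of the hole. Choose a probability vector $\beta_i$ on $\mathbb Z$, supported in the middle third of this interval, with $\beta_i\le C/k$ and $|D\beta_i|\le C/k^2$. Put $\beta(q)=\prod_i\beta_i(q_i)$ and
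$$\ell'f(z)=\sum_q\beta(q)\,\ell f(q+kz).$$
Summation by parts gives $D_1\ell'f(0)=\sum_qj(q)D_1\ell f(q)$, where
$$j(q)=\sum_{t\le q_1}\big(\beta_1(t)-\beta_1(t-k)\big)\prod_{i>1}\beta_i(q_i).$$
We have $|j|\le Ck^{1-d}$ and $\operatorname{osc}_qj\le Ck^{-d}$. For large $k$, all cells within distance 2 of the support of $j$ lie in $Z\cup(Z+ke_1)$. Lemma 3 with $\eta=jA^{-1}e_1$, together with (3), gives
$$|D_1\ell'f(0)|^2\le\big(C\Lambda^{1/2}+K/k\big)^2\,k^{2-d}\sum_{q\in Z\cup(Z+ke_1)}E_q(f).\tag{7}$$
For large $k$, the first factor is at most $L=C\Lambda$. The other directions are identical. Since $\tau\ge1$, this proves (L) at level $n+1$.

Apply (7) to the minimizer in (2) with $\xi=e_1$. This gives $1\le2L(A_n^+)_{11}$, and hence $\tau\le2L$.

**Step 2: bounded correctors.** Let $\hat u_i=v_i+\hat w_i$ minimize $E_0$ over periodic $\hat w_i$ with $|\hat w_i|\le t_0$. Use the truncation of $w_i$ as a competitor. By (5),
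$$E_0(\hat u_i)\le E_0(u_i)+\int_{Q_0\cap\{|w_i|>t_0\}}|\nabla v_i|^2dm\le1+K/t_0^2\le2\tag{8}$$
for a suitable constant $t_0$ of type $K$.

Let $h\in H^1(X)$ be bounded with compact support. The function $(1-t\sum_zh(\cdot-z)^2)\hat w_i$ is a competitor for small $t>0$. Hence $\int\nabla\hat u_i\cdot\nabla(h^2\hat w_i)\,dm\le0$. Expanding and using Cauchy–Schwarz gives
$$\|h\nabla\hat u_i\|_{L^2(m)}\le\|h\nabla v_i\|_{L^2(m)}+2t_0\|\nabla h\|_{L^2(m)}.$$
By truncation this also holds for unbounded $h$.

Take $h=(f-\ell f(q))\sum_{y\in\{0,1\}^d}\varphi_{q+y}$, which equals $f-\ell f(q)$ on the cell $q$. Then (U), (L) and (S) yield
$$\int_{Q_q}(f-\ell f(q))^2|\nabla\hat u_i|^2dm\le K\sum_{|p-q|\le1}E_p(f),\tag{9}$$
provided $f$ is defined on all cells within distance 2 of $q$.

**Step 3: the new partition of unity.** Let $\psi(x)=\prod_i(1-|x_i|/k)_+$. Let $\theta$ be the indicator of the lattice points at distance more than 4 from all holes $b+aH+kz$ and all block boundaries. Define
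$$\varphi'=[\psi]+\sum_i[\theta\,\partial_i\psi]\,\hat w_i .$$
This function vanishes outside $[-k,k]^d$. Its $k\mathbb Z^d$-translates sum to 1, because those of $\psi$ do and $\theta$ is periodic. Also $|\varphi'|\le1+K/k\le2$.

Call $q\in Z$ *inner* if $\theta=1$ at all its vertices. At most $Ck^{d-1}$ cells of $Z$ are not inner. On an inner cell, (4) gives
$$\Big|\nabla\varphi'-\sum_i\partial_i\psi(q)\nabla\hat u_i\Big|\le Kk^{-2}\Big(\omega^{1/2}+\sum_i|\nabla\hat u_i|\Big).$$
By (8), $E_q(\varphi')\le Ck^{-2}$ there when $k$ is large. On every cell,
$$|\nabla\varphi'|\le Kk^{-1}\Big(\omega^{1/2}+\sum_i|\nabla\hat u_i|\Big).$$
The terms $|\nabla\hat u_i|$ are needed only if $\theta=1$ at some vertex of the cell. In that case all cells within distance 2 are retained and lie in the same block, so (9) applies. The same estimates hold for the translates of $\varphi'$.

In the present coordinates, the measure associated with the new frame is
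$$d\nu'=\tau k^{2-d}\sum_z|\nabla\varphi'(\cdot-kz)|^2dm+\frac{dx}{N|X\cap Q_0|}$$
on the retained cells. We have shown that
$$\nu'(Q_q)\le CLk^{-d}\quad(q\text{ inner}),\qquad\nu'(Q_q)\le Kk^{-d}\quad(q\in Z).\tag{10}$$
Moreover, for $f$ defined on the cells of $Z$, with $E_Z(f)=\sum_{q\in Z}E_q(f)$,
$$\sum_{q\in Z}\int_{Q_q}(f-\ell f(q))^2d\nu'\le Kk^{-d}E_Z(f).\tag{11}$$
By (10), $\nu'([0,k]^d)\le CL+K/k$. This proves (U).

**Step 4: condition (S).** Extend $\ell f$ from $Z$ to a function $\bar g$ on the whole block by Lemma 1. Then $\sum|D\bar g|^2\le CL\,E_Z(f)$. Let $p=2d/(d-1)$. The Sobolev–Poincaré inequality on a discrete cube and the bound $\beta\le Ck^{-d}$ give
$$\Big(k^{-d}\sum|\bar g-\ell'f(0)|^p\Big)^{2/p}\le CL\,k^{2-d}E_Z(f).$$
Apply Hölder's inequality separately to the inner cells and to the others. The latter form a fraction at most $C/k$ of the block, and $1-2/p=1/d$. With (10) and (11), we obtain
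$$\int_{[0,k]^d}(f-\ell'f(0))^2d\nu'\le\big(CL^2+Kk^{-1/d}+Kk^{-2}\big)\,k^{2-d}E_Z(f).$$
Since $\tau\ge1$, this proves (S) for large $k$. ∎

## 4. The change in the effective matrix

In this section we consider a sequence of admissible triples and levels $n$ such that
$$k\to\infty,\qquad a/k\to\alpha,\qquad\operatorname{ecc}(A_j)\le\Lambda\ \text{ for }j\le n,\qquad A_n\to A_\infty.\tag{12}$$
The level $n$ may vary arbitrarily along the sequence. By Proposition 4, all levels up to $n$ eventually have frames with fixed constants. Implied constants may now depend on fixed test functions.

We use a standard consequence of de Rham's theorem. On a Lipschitz domain in $\mathbb R^d$ or $\mathbb T^d$, the smooth compactly supported divergence-free fields are dense in the orthogonal complement of the square-integrable gradients.

We also use the fields
$$(G_\zeta)_i=\frac1{d-1}\sum_j\partial_j\big(\vartheta(x)(\zeta_ix_j-\zeta_jx_i)\big),$$
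where $\vartheta\in C_c^\infty(\mathbb R^d)$ is fixed and equals 1 near $H\cup\{0\}$. The field $G_\zeta$ is divergence-free and equals $\zeta$ near $H\cup\{0\}$.

**Proposition 5.** *Under (12), $A_n^+\to\Phi_\alpha(A_\infty)$.*

*Proof.* Work at level $n$ and translate by $-b$.

For the upper bound when $\alpha>0$, insert $\mathcal I(k\psi(\cdot/k))$ into (2), where $\psi-\xi\cdot x$ is smooth and periodic. By Lemma 2, its energy divided by $k^d$ converges to $\int_{\mathbb T^d\setminus\alpha H}A_\infty\nabla\psi\cdot\nabla\psi$. Minimize over $\psi$. When $\alpha=0$, use $A_n^+\le A_n$.

For the lower bound, let $J$ be smooth, periodic, divergence-free, and zero near $\alpha H$. Let $f$ minimize (2), and put $\eta(q)=A_n^{-1}J(q/k)$. The function $\ell f(q)-\xi\cdot q$ is periodic. So Lemma 3, (L) and (6) give
$$k^{-d}\sum_{q\in Z}\eta(q)\cdot\Pi_qf=k^{-d}\sum_{q\in Z}\widehat J(q)\cdot D\ell f(q)+o(1)=\xi\cdot\int_{\mathbb T^d}J+o(1).$$
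By (3), $E_q(f)\ge2\eta\cdot\Pi_qf-A_n\eta\cdot\eta$. Therefore
$$\liminf A_n^+\xi\cdot\xi\ge\int_{\mathbb T^d}\big(2\xi\cdot J-A_\infty^{-1}J\cdot J\big).$$
If $\alpha>0$, let $J$ tend in $L^2$ to $A_\infty\nabla\psi$, extended by zero, where $\psi$ is the minimizer defining $\Phi_\alpha(A_\infty)\xi\cdot\xi$. If $\alpha=0$, take $J=A_\infty\xi-\sum_zG_{A_\infty\xi}((\cdot-z)/s)$ and let $s\to0$. ∎

For $\alpha=0$ we need the next term. Let $\mathcal G\subset L^2(\Omega;\mathbb R^d)$ be the space of square-integrable gradients on $\Omega=\mathbb R^d\setminus H$. Gradients of $C_c^\infty(\mathbb R^d)$ functions are dense in $\mathcal G$, by extension across $H$. Since $G_\zeta-\zeta$ is divergence-free and vanishes on $H$,
$$\int_\Omega(G-\zeta)\cdot\nabla\chi=0\tag{13}$$
whenever $G\in G_\zeta+\mathcal G^\perp$ and $\chi\in H^1(\Omega)$ has bounded support.

Define the classical *added mass* matrix $M(A)$ by
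$$\begin{aligned}M(A)\xi\cdot\xi&=\sup_{\chi\in C_c^\infty(\mathbb R^d)}\int_\Omega\big(2A\xi\cdot\nabla\chi-A\nabla\chi\cdot\nabla\chi\big)\\&=\max_{V\in\mathcal G}\int_\Omega\big(2G_{A\xi}\cdot V-AV\cdot V\big)=\min_{G\in G_{A\xi}+\mathcal G^\perp}\int_\Omega A^{-1}G\cdot G.\end{aligned}\tag{14}$$
The equalities follow from (13) and orthogonal projection. The last expression is also the infimum over smooth compactly supported divergence-free $G$ equal to $A\xi$ near $H$. Taking $\chi$ to be a small negative multiple of $\vartheta(x)\,\xi\cdot x$ shows that $M(A)$ is positive definite.

**Proposition 6.** *Under (12) with $\alpha=0$,*
$$(k/a)^d\,(A_n-A_n^+)\to|H|A_\infty+M(A_\infty).$$

*Proof.* The hole may consist of only a few cells of level $n$, so we work at level $n-1$.

Let $X'$ be $X$ with the *small holes* $b+aH+k\mathbb Z^d$ removed. Put $r=ak$. After translating by $-kb$, the next set $X''$ is $X'$ with the *large holes* $rH+k^2\mathbb Z^d$ removed. The corresponding matrices are
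$$A=A_{n-1},\qquad A'=B_n/c_{n-1},\qquad A''=B_{n+1}/c_{n-1}.$$
If $n=0$, take instead $X=X'=\mathbb R^d$ with no small holes, $A=A'=I$, and $A''=B_1$. Proposition 5, applied along subsequences, shows that $A$ and $A'$ both tend to $A_\infty$. It therefore suffices to find the limit of $(k/a)^d(A'-A'')$.

Let $u'$ be the minimizer on $X'$ with slope $\xi$. Let $E''$ denote energy on one period of $X''$. A large hole is a union of blocks, so
$$k^{2d}A''\xi\cdot\xi=(k^{2d}-|H|r^d)\,A'\xi\cdot\xi-W,\qquad W=\max_f\big(2E''(u',f)-E''(f)\big),$$
where $f$ is $k^2\mathbb Z^d$-periodic on $X''$. Since $r^d/k^{2d}=(a/k)^d$, we must prove that $W/r^d\to M(A_\infty)\xi\cdot\xi$.

Let $B=[-Rr,Rr]^d$. Here $R$ is a fixed integer such that $(2-R,R-2)^d$ contains $H$ and the support of the test function under consideration. The box $B$ is a union of blocks and eventually fits inside one period. We use two facts.

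- **(a)** Only $O((a/k)^dr^d)=o(r^d)$ cells of $B$ lie within distance 5 of a small hole.
- **(b)** The energy of $u'-u_\xi$ on $X'\cap B$ is $o(r^d)$. Indeed, by orthogonality, its energy in each block is at most $k^d(A-A')\xi\cdot\xi$.

*Lower bound.* For $\chi\in C_c^\infty(\mathbb R^d)$, test with the periodization of $\mathcal I(r\chi(\cdot/r))$. Lemma 2, (a) and (b) give
$$\liminf W/r^d\ge\int_\Omega\big(2A_\infty\xi\cdot\nabla\chi-A_\infty\nabla\chi\cdot\nabla\chi\big).$$
Take the supremum over $\chi$.

*Upper bound.* Let $f$ be a maximizer, so that $W=E''(u',f)=E''(f)$. Fix a smooth compactly supported divergence-free $G$ equal to $A_\infty\xi$ near $H$.

Any function on the cells of $X''\cap B$ extends to all cells of $B$ with discrete energy increased by at most a factor $C$. To see this, apply Lemma 1 first in each block and then to the large hole. Apply this extension to $\ell f$. By (L) and the discrete Poincaré inequality, after subtracting a constant from $f$, the sum of $(\ell f)^2$ over the cells of $X''\cap B$ is $O(r^2W)$.

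Choose a $C/r$-Lipschitz function $\kappa$, with values in $[0,1]$, that equals 1 on $(1-1/R)B$ and vanishes outside $(1-1/(2R))B$. Put $f_1=[\kappa]f$. By (4), (U) and (S),
$$E_q(f_1)\le K\big(E_q(f)+r^{-2}\ell f(q)^2\big).$$
Thus $f_1$ has energy $O(W)$.

On the torus of period $k^2$, the function $f-f_1$ vanishes near the large hole. It therefore extends by zero to $X'$, and so is orthogonal to $u'$. Write $\simeq$ for equality up to $o(r^{d/2})W^{1/2}$. By (b),
$$W=E''(u',f_1)\simeq\sum_q\xi\cdot\Pi_qf_1,\tag{15}$$
where the sum is over the cells of $X''\cap B$.

Split $\xi=\eta_0(q)+\eta_1(q)$, where $\eta_0(q)=A_\infty^{-1}G(q/r)$. On the cells where $\eta_0\ne0$ we have $f_1=f$. So (3) gives
$$\sum_q\eta_0\cdot\Pi_qf_1\le r^{d/2}\Big(\int_\Omega A_\infty^{-1}G\cdot G+o(1)\Big)^{1/2}W^{1/2}.\tag{16}$$

The field $\eta_1$ vanishes within a distance of order $r$ of the large hole. Let $\theta$ be the indicator of the cells of $B$ at distance more than 2 from every cell of a small hole. By (a), $\sum_q(\operatorname{osc}_q(\theta\eta_1))^2=o(r^d)$.

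Extend $\ell f_1$ across the holes in $B$ as above, and by zero outside $B$. Since $f_1$ vanishes near $\partial B$, the resulting function $g$ satisfies $\sum|Dg|^2=O(W)$. Put $J=A_\infty\xi-G$. Then (a), Lemma 3 and (6) give
$$\sum\eta_1\cdot\Pi_qf_1\simeq\sum\theta\eta_1\cdot\Pi_qf_1\simeq\sum\theta A\eta_1\cdot Dg\simeq\sum_{\mathbb Z^d}\widehat J\cdot Dg=0.$$
Together with (15) and (16), this gives $\limsup W/r^d\le\int_\Omega A_\infty^{-1}G\cdot G$. Take the infimum over $G$. ∎

## 5. The holes control the anisotropy

In a sufficiently anisotropic medium, a small hole of any shape reduces the largest conductivity by a greater proportion than the smallest. The next lemma makes this precise.

**Lemma 7.** *There is $\Lambda_0=\Lambda_0(H)>1$ with the following property. If $\operatorname{ecc}(A)\ge\Lambda_0$, and $\xi,\zeta$ are unit eigenvectors for $\lambda_{\max}(A),\lambda_{\min}(A)$ respectively, then*
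$$\frac{M(A)\xi\cdot\xi}{\lambda_{\max}(A)}>\frac{M(A)\zeta\cdot\zeta}{\lambda_{\min}(A)}.$$

*Proof.* Suppose not. Then there are matrices $A^{(j)}$ with extreme eigenvalues $1$ and $\varepsilon_j\to0$, and corresponding eigenvectors $\xi_j,\zeta_j$, for which the left side $m_j^+$ is at most the right side $m_j^-$. Pass to a subsequence with $A^{(j)}\to\bar A$, $\xi_j\to\xi$ and $\zeta_j\to\zeta$. Note that $\bar A\xi=\xi$.

*The weak direction.* By (14),
$$m_j^-=\max_{V\in\mathcal G}\int_\Omega\big(2G_{\zeta_j}\cdot V-\varepsilon_j^{-1}A^{(j)}V\cdot V\big).$$
Since $\varepsilon_j^{-1}A^{(j)}\ge I$, the numbers $m_j^-$ are bounded. The maximizers satisfy
$$\|V_j\|_2^2\le\varepsilon_j^{-1}\int_\Omega A^{(j)}V_j\cdot V_j=m_j^-.$$
Along a further subsequence they converge weakly to some $V=\nabla\chi\in\mathcal G$, and $\bar AV=0$. In particular $\xi\cdot V=0$, so $\partial_\xi V=\nabla(\xi\cdot V)=0$ in $\Omega$.

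Let $B$ be a closed ball containing $H$. Each point outside $B$ lies in an open half-infinite tube parallel to $\xi$ that misses $B$. Since $V\in L^2$, it vanishes on that tube. We may therefore normalize $\chi$ to be zero outside $B$.

Put $T=\{x\in\Omega:\chi(x)\ne0\}\subset B$. Then $V=0$ almost everywhere off $T$. By (13) and weak lower semicontinuity,
$$\limsup m_j^-\le\int_T\big(2\zeta\cdot V-|V|^2\big)\le|T|.\tag{17}$$

*The strong direction.* Let $G^{(j)}\in G_{\xi_j}+\mathcal G^\perp$ attain the minimum in (14). Then
$$\|G^{(j)}\|_2^2\le\|(A^{(j)})^{-1/2}G^{(j)}\|_2^2=m_j^+\le m_j^-.$$
A weak subsequential limit $G$ belongs to $G_\xi+\mathcal G^\perp$ and takes values in the range of $\bar A$. Hence $G\cdot V=0$ almost everywhere. By (17), $\|G\|_2^2\le|T|$.

Apply (13) to the function $(\xi\cdot x)\min(|\chi|/s,1)$. Since $(G-\xi)\cdot\nabla\chi=0$, we get
$$\int_\Omega(G\cdot\xi-1)\min(|\chi|/s,1)=0.$$
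Letting $s\downarrow0$ gives $\int_TG\cdot\xi=|T|$. Consequently
$$\|G-\xi1_T\|_2^2=\|G\|_2^2-|T|\le0,$$
so $G=\xi1_T$.

Finally, apply (13) to a smooth compactly supported function equal to $\xi\cdot x$ near $B$. This gives $|T|+|H|=0$, a contradiction. ∎

Now let $\alpha>0$ be balanced, and put $\operatorname{ecc}_*(A)=\operatorname{ecc}(A_*^{-1/2}AA_*^{-1/2})$. The map $\Phi_\alpha$ is monotone and homogeneous of degree one. Hence it is continuous on positive definite matrices.

**Lemma 8.** *We have $\lambda<1-\alpha^d|H|$. If $\operatorname{ecc}_*(A)>1$, then $\operatorname{ecc}_*(\Phi_\alpha(A))<\operatorname{ecc}_*(A)$.*

*Proof.* Let $\psi$ be the minimizer defining $\Phi_\alpha(A_*)\xi\cdot\xi$, where $\xi\ne0$. It is not affine. Otherwise its Euler–Lagrange equation would give $\int_{\alpha H}A_*\xi\cdot\nabla\chi=0$ for every smooth periodic $\chi$, which fails when $\chi=\xi\cdot x$ near $\alpha H$. This proves the first claim.

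Scale $A$ so that $A_*\le A\le\kappa A_*$, where $\kappa=\operatorname{ecc}_*(A)$. Then
$$\lambda A_*\xi\cdot\xi\le\Phi_\alpha(A)\xi\cdot\xi\le\int_{\mathbb T^d\setminus\alpha H} A\nabla\psi\cdot\nabla\psi\le\kappa\lambda A_*\xi\cdot\xi .$$
It suffices to show that the last inequality is strict. Equality would force $(\kappa A_*-A)\nabla\psi=0$, and hence $\partial_v\psi=0$ for some $v\ne0$.

Choose $i$ with $v_i\ne0$. The connected domain $\mathbb R^d\setminus(\alpha H+\mathbb Z^d)$ contains a slab $\{t_1<x_i<t_2\}$. Extend $\psi$ from this slab so that it is constant in the direction $v$. The result is an entire solution of $\operatorname{div}(A_*\nabla\psi)=0$. By analyticity it agrees with $\psi$ on the whole domain and has periodic gradient. By Liouville's theorem it is affine, a contradiction. ∎

**Proposition 9.** *In the setting of Theorem B, there is $\Lambda$ such that all but finitely many carpets of the sequence satisfy $\operatorname{ecc}(A_n)\le\Lambda$ for every $n$.*

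*Proof.* *Case $\alpha>0$.* Put $\kappa=\max(2,\operatorname{ecc}_*(I))$. We show that eventually $\operatorname{ecc}_*(A_n)\le\kappa$ for all $n$. If not, for infinitely many carpets choose the first $n$ with $\operatorname{ecc}_*(A_{n+1})>\kappa$. A subsequence satisfies (12), with $\operatorname{ecc}_*(A_\infty)\le\kappa$. Proposition 5 and Lemma 8 give
$$\operatorname{ecc}_*(A_{n+1})\to\operatorname{ecc}_*(\Phi_\alpha(A_\infty))<\kappa,$$
a contradiction.

*Case $\alpha=0$.* Take $\Lambda=\Lambda_0$. If the claim fails, choose the first $n$ with $\operatorname{ecc}(A_{n+1})>\Lambda_0$, and pass to a subsequence satisfying (12). Both $A_n$ and $A_n^+$ tend to $A_\infty$, so $\operatorname{ecc}(A_\infty)=\Lambda_0$.

We may assume that unit eigenvectors for the largest and smallest eigenvalues of $A_n^+$ converge to $\xi$ and $\zeta$. These are corresponding eigenvectors of $A_\infty$. Evaluate the expansion of Proposition 6 on the eigenvectors of $A_n^+$. With $t=(a/k)^d$, we obtain
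$$\lambda_{\max}(A_n^+)\le1-t\big(|H|+M(A_\infty)\xi\cdot\xi+o(1)\big),$$
$$\frac{\lambda_{\min}(A_n^+)}{\lambda_{\min}(A_n)}\ge1-t\Big(|H|+\frac{M(A_\infty)\zeta\cdot\zeta}{\lambda_{\min}(A_\infty)}+o(1)\Big).$$
By Lemma 7, eventually $\operatorname{ecc}(A_{n+1})<\operatorname{ecc}(A_n)\le\Lambda_0$, a contradiction. ∎

## 6. Proofs of Theorems A and B

Discard finitely many terms of the sequence in Theorem B. By Propositions 4 and 9, every level of every remaining carpet has a $(U,L,S)$-frame. From now on, $C$ and the constants in $\asymp$ may depend on the carpet, but not on the level or scale.

### The exponent

Let $g_j$ be $k^{-jd}$ times the sum over $i$ of the minimal discrete energy, per period, of functions on the unit cubes of $X_j$ satisfying $g(q+k^jz)=g(q)+k^jz_i$. We claim that
$$c_{n+j}\asymp c_n\,g_j.$$
Indeed, $k^{-n}X_{n+j}$ is the union of the level-$n$ cells indexed by the unit cubes of $X_j$. The map $f\mapsto\ell f$ and (L) give $g_j\le C\operatorname{tr}(B_{n+j})/c_n$. Conversely, average a discrete competitor over the cubes at each vertex and apply $[\,\cdot\,]$. Then (G), (4) and (U) give the reverse bound.

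Taking $n=0$ shows that $g_j\asymp c_j$. Thus $c_{n+j}\asymp c_nc_j$. Fekete's lemma, applied in both directions, gives $c_n\asymp\gamma^n$ for some $\gamma$. By Proposition 4, $1/(2L)\le\gamma\le1$. Define $d_w$ by
$$k^{d_w-2}=\frac{N}{k^d\gamma}.\tag{18}$$
Along the sequence, $d_w\to2$ and $d_f\to d$, so $d_s\to d$. We next show that eventually $d_w>2$, which gives $1<d_s<d_f$.

Suppose $\alpha>0$, and let $\varepsilon\in(0,1)$. Proposition 5 and compactness show that eventually, for all $n$,
$$(1-\varepsilon)\Phi_\alpha(B_n)\le B_{n+1}\le(1+\varepsilon)\Phi_\alpha(B_n).$$
Compare $B_0$ with multiples of $A_*$ and iterate. This gives $(1-\varepsilon)\lambda\le\gamma\le(1+\varepsilon)\lambda$. Hence $\gamma\to\lambda$. The formula in Theorem B follows, and Lemma 8 gives $d_w>2$.

Suppose $\alpha=0$, and put $t=(a/k)^d$. If $\gamma\ge1-t|H|$ infinitely often, choose levels $n$ with
$$\lambda_{\max}(A_n^+)=c_{n+1}/c_n\ge1-t|H|-t^2.$$
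Along a subsequence this contradicts Proposition 6, because $M(A_\infty)$ is positive definite. So again $d_w>2$ eventually.

### Functional inequalities on the pre-carpet

Put $\Psi(r)=\max(r^2,r^{d_w})$. For $n\ge0$, the *$n$-cells* of $\widehat F$ are the sets $k^nq+\widehat F_n$ with $Q_q\subset\widehat F$. For $n<0$, they are the grid cubes of side $k^n$ contained in $\widehat F$.

Rescale the level-$n$ frame by $k^n$, using the level-0 frame when $n<0$. This gives a partition of unity $\varphi_z^{(n)}$, a weight $\omega_n=\sum_z|\nabla\varphi_z^{(n)}|^2$, and an average $\ell_Q$ on each $n$-cell $Q$. For $n\ge0$, (18) gives $N^nc_n^{-1}k^{n(2-d)}\asymp\Psi(k^n)$. The frame inequalities therefore imply, for all $n\in\mathbb Z$ and all $n$-cells $Q,Q'$ with a common face,
$$\int_Q(f-\ell_Qf)^2+|Q|\,|\ell_Qf-\ell_{Q'}f|^2\le C\Psi(k^n)\int_{Q\cup Q'}|\nabla f|^2,\tag{19}$$
$$\int_Qf^2\omega_n\le C\int_Q|\nabla f|^2+\frac C{\Psi(k^n)}\int_Qf^2.\tag{20}$$
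The first term of (19) needs only the energy on $Q$. To obtain (20), write $f=(f-\ell_Qf)+\ell_Qf$, use (S) and (U), and note that
$$|Q|(\ell_Qf)^2\le2\int_Qf^2+2\int_Q(f-\ell_Qf)^2.$$

Let $B(x,r)$ denote Euclidean balls in $\widehat F$. Counting cells gives $|B(x,r)|\asymp\min(r^d,r^{d_f})$.

The boundary of the cube containing an $n$-cell lies in that cell. For $n\ge1$, the boundary of any of its $(n-1)$-cells can be joined to this outer boundary by a path of length at most $Ck^n$ along subcell boundaries. Summing over levels shows that an $n$-cell has geodesic diameter at most $Ck^n$.

If $n$ is the least integer with $k^n\ge2r$, then all $n$-cells meeting $B(x,r)$ share a vertex. By (G), the $n$-cells at that vertex are connected through faces. It follows that the Euclidean and geodesic metrics on $\widehat F$ are comparable. With (19), it also follows that
$$\inf_{c\in\mathbb R}\int_{B(x,r)}(f-c)^2\le C\Psi(r)\int_{B(x,Cr)}|\nabla f|^2.\tag{PI}$$

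Given $x$ and $R,r>0$, take the largest $n$ with $\sqrt d\,k^n\le r/10$. Let $\phi$ be the truncation to $[0,1]$ of the sum of those $\varphi_z^{(n)}$ with $|k^nz-x|\le R+r/2$. Then $\phi=1$ near $B(x,R)$, and $\phi$ has compact support in $B(x,R+r)$. Every cell on which $\nabla\phi\ne0$ lies in $Y=B(x,R+r)\setminus B(x,R)$, and $|\nabla\phi|^2\le C\omega_n$. Summing (20) gives
$$\int_Yf^2|\nabla\phi|^2\le C\int_Y|\nabla f|^2+\frac C{\Psi(r)}\int_Yf^2.\tag{CSA}$$

### Regularity

We use the following theorem of Grigor'yan, Hu and Lau [GHL, Theorems 1.1 and 1.2]; see also [AB].

> Consider a strongly local regular Dirichlet form on a metric measure space with precompact balls, volume doubling and reverse volume doubling. Let $\Psi$ be an increasing homeomorphism of $(0,\infty)$ with $C^{-1}(R/r)^\beta\le\Psi(R)/\Psi(r)\le C(R/r)^{\beta'}$ for $r\le R$, where $1<\beta\le\beta'$. Then (PI) and (CSA) imply the elliptic Harnack inequality on balls. They also imply that there is a heat kernel satisfying
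> $$p_t(x,y)\le\frac{C}{|B(x,\Psi^{-1}(t))|}\exp\Big(-c\sup_{r>0}\Big\{\frac{c\,\operatorname{dist}(x,y)}r-\frac t{\Psi(r)}\Big\}\Big),$$
> and $p_t(x,y)\ge c/|B(x,\Psi^{-1}(t))|$ when $\operatorname{dist}(x,y)\le c\Psi^{-1}(t)$.

These bounds imply the parabolic Harnack inequality and scale-invariant Hölder continuity of the kernel. If the metric is comparable to a geodesic metric, chaining gives the matching off-diagonal lower bound. See [BGK] for both facts.

The Neumann form on $\widehat F$ is strongly local and regular, since the boundary is Lipschitz. We have verified the other hypotheses.

Evaluating the supremum gives (R2). When $|x-y|>t\ge1$, powers of $t$ are absorbed by the exponential. For (R1), chain a bounded number of balls of radius comparable to $k^{n-1}$ along a path in $\widehat F_{n-1}$.

For (R3), put
$$p^{(n)}_t(x,y)=N^np_{k^{nd_w}t}(k^nx,k^ny).$$
This is a symmetric conservative transition density on $k^{-n}\widehat F$ with respect to $(k^d/N)^ndx$. These measures converge vaguely to a multiple of Hausdorff measure on $\widetilde F$.

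By Hölder continuity and Arzelà–Ascoli, a subsequence of $p^{(n)}$ converges locally uniformly for $t>0$. The limit has the two-sided bounds (1) for all $t>0$. The upper bounds in (R2) give uniform exponential tails, so total mass one and the Chapman–Kolmogorov identity pass to the limit. Continuity and (1) give the Feller property. Finally, (1) bounds the $s$th moment of an increment over time $t$ by $C_st^{s/d_w}$. Kolmogorov's criterion gives continuous paths. This proves Theorem B. ∎

**Proof of Theorem A.** If part 1 failed, there would be nonregular carpets with $a/k\to0$, and hence $k\to\infty$. This contradicts Theorem B.

In part 2, the symmetric matrix $\Phi_\alpha(I)$ commutes with an irreducible group, so it is a positive multiple of $I$. Thus every $\alpha\in[0,1/(l_H+2\delta)]$ is balanced. Any infinite set of admissible triples contains a sequence with $k\to\infty$ and $a/k$ convergent. Theorem B applies to that sequence. ∎

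## 7. Proof of Theorem C

For $s,t\in(0,1)$, put $\sigma=\big(1-s+\frac s{1-t}\big)^{-1}$. A direct calculation shows that $\sigma-(1-s)$ has the same sign as $1-t(2-s)$.

**Part 1.** Let $s=\alpha h_1$ and $t=\alpha h_2$. By reflection symmetry of the periodic array of rectangles,
$$\Phi_\alpha(\operatorname{diag}(1,y))=\operatorname{diag}(\phi_1(y),\phi_2(y)).$$

As $y\to\infty$, the minimizers for $\phi_1(y)$ are bounded in $H^1$ modulo constants, and every weak limit depends only on $x_1$. Vertical sections have length $1-t$ over an interval of length $s$, and length 1 elsewhere. Cauchy–Schwarz therefore gives $\liminf\phi_1(y)\ge\sigma$.

For $\phi_2$, use the test function
$$(1-\vartheta(x_1))\,x_2+\vartheta(x_1)\lfloor x_2-t/2\rfloor,$$
where $\vartheta$ is smooth, periodic and supported in $(0,s)+\mathbb Z$. Its jumps lie inside the holes. Let $y\to\infty$, and then let $\vartheta$ approach the indicator of $(0,s)+\mathbb Z$. This gives $\limsup\phi_2(y)/y\le1-s<\sigma$.

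Thus $\phi_2(y)<y\phi_1(y)$ for large $y$. Exchanging the coordinates gives the opposite inequality for small $y$. By continuity, equality holds for some $y$. We may take $A_*=\operatorname{diag}(1,y)$.

**Part 2.** Let $s=ah_1/k$ and $t=ah_2/k$. After exchanging coordinates if necessary, $\sigma<1-s$.

Let $m(x_1)$ be the length of the vertical section of $\widehat F_n$ at $x_1$. By self-similarity, $\int_0^{k^n}m^{-1}=\sigma^{-n}$. Hence
$$f(x)=\sigma^n\int_0^{x_1}m^{-1}$$
has Dirichlet integral $\sigma^n$ on $\widehat F_n$. Let $h$ minimize the Dirichlet integral among functions equal to $f$ on the top and right sides of $[0,k^n]^2$. Then $h$ is positive and harmonic in $D_n\cap\widehat F$, and $\int|\nabla(h-f)|^2\le\sigma^n$.

Fix $j\ge2$, and consider the vertical strips over $[0,k^{n-j}]$ and $[k^{n-1}-k^{n-j},k^{n-1}]$. On the first, $f\le(\sigma/k)^j$. On the second, $f\ge\sigma/k-(\sigma/k)^j$.

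In each strip, the abscissae of vertical lines that miss all holes have measure $(k(1-s))^{n-j}$. Since $h-f$ vanishes on the top side, Fubini's theorem and Cauchy–Schwarz give a line in each strip on which
$$\sup|h-f|^2\le\frac{2k^n\sigma^n}{(k(1-s))^{n-j}}.$$
The right side tends to zero as $n\to\infty$. Letting $n\to\infty$ and then $j\to\infty$ shows that $\inf h/\sup h$, taken over $D_{n-1}\cap\widehat F$, tends to zero. So (R1) fails. ∎
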